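\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ash}{arcsinh}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\Bx}{\mathcal B}
\newcommand{\ee}{\mathsf e}
\newcommand{\nn}{\mathbf n}
\newcommand{\bt}{\bar\theta}
\newcommand{\bd}{\bar d}

\title[Blow-up for supercritical SQG]{Finite-time blow-up for the smoothly forced SQG equation in the whole supercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

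\begin{abstract}
We prove finite-time singularity formation for the surface quasi-geostrophic equation on $\R^2$ with dissipation $\nu\Lambda^\alpha$, for every supercritical order $\alpha\in[0,1)$ and every $\nu\ge0$. The force is smooth in space and time, also across the singular time. The solution starts from rest and stays bounded in $L^2\cap L^\infty$, but
\[
\lim_{t\nearrow1}\|\theta(\cdot,t)\|_{C^s}=\infty\qquad\text{for every } s>0 .
\]
Thus, once a smooth force is allowed, the exponent $\alpha=1$ of the global regularity theory cannot be lowered. The proof iterates a weak instability of the shear layer $(\ash y)^j$. The cat's eyes of the unstable wave compress the center of the layer into a much thinner copy of the same layer, with almost no loss of amplitude.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study smooth solutions of the forced surface quasi-geostrophic (SQG) equation with fractional dissipation,
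\begin{equation}\label{sqg}
\left\{
\begin{aligned}
&\E(\theta):=\partial_t\theta+v(\theta)\cdot\nabla\theta+\nu\Lambda^\alpha\theta=F,\qquad z=(x,y)\in\R^2,\ t\ge0,\\
&v(\theta)=(\partial_y,-\partial_x)\Lambda^{-1}\theta,\\
&\theta(\cdot,0)=\theta_{\rm in},
\end{aligned}
\right.
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$ and $\nu\ge0$. The strongest known a priori bound is the maximum principle \cite{CC}. The scaling $\theta\mapsto\lambda^{\alpha-1}\theta(\lambda z,\lambda^\alpha t)$ preserves the $L^\infty$ norm when $\alpha=1$. This case is called critical, and the range $\alpha<1$ supercritical.

Constantin, Majda and Tabak \cite{CMT} proposed SQG as a two-dimensional model for singularity formation in the Euler equations. With dissipation it plays the same role for the Navier--Stokes equations. For $\nu>0$, smooth solutions are global if $\alpha>1$ \cite{CW99}. They are also global if $\alpha=1$, by the theorems of Kiselev, Nazarov and Volberg \cite{KNV} and of Caffarelli and Vasseur \cite{CV}; see \cite{CTV} for the forced periodic problem. Global regularity survives a logarithmic weakening of the critical dissipation \cite{DKSV}. For $\alpha<1$ only partial results are known. A solution is smooth as long as it stays bounded in $C^s$ for some $s>1-\alpha$ \cite{CW08}, solutions are eventually regular \cite{Dab}, and data of a given size produce global solutions if $\alpha$ is close enough to $1$ \cite{CZV}. Whether regularity can fail for every $\alpha<1$, or even for one such $\alpha$, is a central question in the subject.

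Much of the recent progress on singularities comes from the multilayer method of C\'ordoba and Mart\'inez-Zoroa. They obtained blow-up for the incompressible porous media (IPM) equation with a spatially smooth force \cite{CMZ}. With Zheng they treated the Navier--Stokes equations with dissipation of small order and a force of finite regularity \cite{CMZZ}. Forces that are smooth in space and time were reached for IPM, Boussinesq and Euler in \cite{ABC,AB}, and for Navier--Stokes in \cite{OAI}. The force has been removed for Euler \cite{OAI} and for IPM \cite{Dai,Zh}. Within the SQG family, the closest earlier work is that of C\'ordoba, Dom\'inguez, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CDLM}. They prove blow-up for the inviscid generalized SQG equations whose velocity is $\gamma\in(0,1)$ derivatives more singular than $\theta$, with a force in $L^1_tH^\kappa$ for $\kappa$ slightly above $2+\gamma$. Their mechanism does not reach SQG itself.

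The purpose of this paper is to settle the smoothly forced problem for SQG for all supercritical exponents.

\subsection{Main result}

\begin{theorem}\label{main}
Let $\alpha\in[0,1)$ and $\nu\ge0$. There exist a force $F:\R^2\times[0,\infty)\to\R$ and a scalar $\theta:\R^2\times[0,1)\to\R$ with the following properties.
\begin{enumerate}
\item The force is smooth, vanishes for $t\ge2$, and satisfies
\[
\sup_{\R^2\times[0,\infty)}(1+|z|^2)\,|\partial_{t,z}^lF|<\infty\qquad\text{for every }l\ge0 .
\]
\item For all $T<1$ and $n\ge 0$ we have $\theta\in C^\infty([0,T];W^{n,2}(\R^2))$, and $\theta$ solves \eqref{sqg} with $\theta_{\rm in}=0$.
\item For every $s>0$,
\[
\lim_{t\nearrow1}\|\theta(\cdot,t)\|_{C^s}=\infty .
\]
\item The solution is bounded in $L^2\cap L^\infty$ on $[0,1)$.
\end{enumerate}
\end{theorem}

The H\"older estimate on which the critical theory rests therefore fails, for every exponent, as soon as $\alpha<1$. The force is essential in our proof, and we make no claim about the unforced equation.

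\subsubsection{Local well-posedness with forcing} The force belongs to $C^\infty([0,\infty);W^{n,2})$ for all $n$. For $n\ge3$ the usual commutator estimate gives
\[
\frac{d}{dt}\|\theta\|_{W^{n,2}}\le C\|\theta\|_{W^{n,2}}^2+\|F\|_{W^{n,2}},
\]
and an $L^2$ estimate for differences gives uniqueness. Hence $\theta$ is the unique smooth finite-energy solution with these data, and $t=1$ is its maximal time of existence.

\subsubsection{Layered structure of the solution} At times $t_n\nearrow1$ the solution looks, near the origin, like a shear layer of thickness $1/\lambda_n$ and amplitude $a_n$. The force perturbs this layer by an amount smaller than every power of $1/\lambda_n$. The equation amplifies the perturbation and turns the center of the layer into the next layer. The decisive property is that $a_n=\lambda_n^{-o(1)}$.

\subsection{Comparison with other finite time singularities}

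For IPM, Boussinesq and Euler, a suitable background amplifies waves of arbitrarily high frequency. As explained in \cite{CDLM}, the odd symbol of $v$ rules this out for SQG. It is also observed there that deforming a wave by a hyperbolic flow does not produce a stronger hyperbolic flow. We avoid both obstructions by alternating two effects. A hyperbolic flow produces a stronger \emph{shear}. An instability of this shear, at a wavelength comparable to its thickness, then produces a new hyperbolic flow.

Dissipation of order close to one adds a further constraint. A structure of amplitude $a$ and frequency $\lambda$ evolves at the rate $a\lambda$ and decays at the rate $\lambda^\alpha$. To cover all $\alpha<1$, each step may lose only an arbitrarily small power of the frequency that it gains. For this reason we work very close to the threshold of instability.

Several ingredients are classical. A cascade of filament instabilities in SQG was observed numerically by Scott and Dritschel \cite{SD}. Critical layers in which the scalar is passive go back to Stewartson \cite{St} and Warn and Warn \cite{WW}. We expand the unstable wave to high order as Grenier does \cite{Gr}, we measure regularity along a curve in the spirit of Chemin \cite{Ch}, and we remove finitely many unstable directions by a degree argument as in \cite{MZ}. The profile of the layer comes from the connection formula of McCoy, Tracy and Wu \cite{MTW}.

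\subsection{Organization of the paper} Section~\ref{sketch} describes the mechanism. Section~\ref{solution} defines layers, states the inductive step (Proposition~\ref{step}), constructs the unstable wave and studies its flow. Section~\ref{forces} corrects the wave until the remaining error can be put into a smooth force. Section~\ref{result} identifies the new layer and proves Theorem~\ref{main}.

\subsection{Notation}
\begin{itemize}
\item We write $\langle z\rangle=(1+|z|^2)^{1/2}$ and $\T=\R/2\pi\mathbb Z$. We fix an even cutoff $\kappa$ with $0\le\kappa\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.
\item Each step has a large parameter $K$. The constants $c,C$ and the symbols $O(\cdot)$, $o(1)$ are uniform in $K$ and in the layer. When $C$ appears as an \emph{exponent}, it is an absolute constant.
\item A quantity is \emph{negligible} if it is $O(K^{-n})$ for all $n$. We write $b_1\lesssim b_2$ if, for every $\epsilon>0$, $b_1\le C_\epsilon K^\epsilon b_2$ up to a negligible term. In particular $\log K\lesssim1$. Bounds that contain a weight are read after dividing by the weight.
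\item A function $g$ has \emph{size} $b$ and \emph{cost} $M$ with respect to a family of vector fields if $|X_1\cdots X_lg|\lesssim bM^l$ for all $l\ge 0$ and all $X_i$ in the family. The implicit constants may depend on $l$.
\end{itemize}

\section{Sketch of the proof}\label{sketch}

Rescale so that the current layer has unit thickness and amplitude. Near the origin,
\[
\theta\approx f_*(y):=(\ash y)^j,\qquad v(\theta)\approx(U(y),0),
\]
where $j$ is a large even integer and $U$ is odd. This shear is unstable for wavenumbers $k$ slightly below a threshold $k_*$. The growth rate $\sigma$ is comparable to $\sqrt{k_*-k}$, so we can make it as small as we like. We let the force excite this mode with a negligible amplitude.

Near $y=0$ the stream function is approximately $\frac12U'(0)y^2+A\cos kx$, with $A$ proportional to $e^{\sigma t}$. Since $f_*$ is very flat there, the scalar is almost passive. Particles move like a pendulum in exponentially growing gravity. In terms of $\chi=kx$ and $r=2k\sqrt{U'(0)A}/\sigma$,
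\begin{equation}\label{piii}
\chi''+\frac1r\chi'=\sin\chi .
\end{equation}
The saddle at the origin has compressed the scalar by a factor $e^r$. We stop at $r=\log K$, where $\sigma=K^{-\delta}$ and $\delta$ is tiny. At that time $A\approx\sigma^2\log^2K$, so the wave is still weak.

Equation \eqref{piii} is a form of Painlev\'e III. Its connection formula says that a particle which ends at distance $\sigma Z/K$ from the unstable manifold started at a height proportional to $\sigma\ash Z$. Since $f_*(y)\approx y^j$ for small $y$, the new profile is $\sigma^jf_*(Z)$. The layer has reproduced itself. Its frequency has grown by $K/\sigma$, while its amplitude has dropped only by $K^{-j\delta}$.

Three difficulties remain.

First, a smooth force can only absorb negligible errors, so the equation must be solved to all orders, everywhere. This includes the thin filament that leaves the saddle. The friction term in \eqref{piii} keeps the filament from returning to a saddle. It is therefore a regular spiral, and the solution is smooth along it.

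Second, the corrections move the spiral by much more than its thickness. We treat its position as an additional unknown.

Third, dissipation destroys the flatness of the layer at its center, and the resulting error grows from step to step. Only finitely many Taylor coefficients are involved. We control them by the choice of the first layer.

\section{The solution}\label{solution}

Let $\varepsilon_0$ be a small absolute constant and $J$ a large absolute integer. Fix an even integer $j\ge(J+100)/\varepsilon_0$, and set
\[
\mu=\frac{1-\alpha}{10},\qquad\beta=\frac{100j}{\mu},\qquad\delta_0=\frac{10^{-5}}\beta .
\]
With a frequency $\lambda$ and an exponent $\delta\in(0,\delta_0]$ we associate
\begin{equation}\label{param}
\begin{gathered}
K=\lambda^\mu,\qquad\sigma=K^{-\delta},\qquad y_0=\sigma^{\varepsilon_0},\\
M=\sigma^{-10},\qquad H=\sigma^{-J},\qquad B=\sigma^{-\beta},\qquad L=B^{100},\qquad\ell=K^{2/3}.
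\end{gathered}
\end{equation}
Thus $1\ll y_0^{-1}\ll\sigma^{-1}\ll M\ll H\ll B\ll L\le K^{1/1000}$. We choose $\varepsilon_0$ and $J$ so that $y_0^{-C}\le\sigma^{-1/100}$ and $M^C\le H^{1/100}$ for the finitely many absolute exponents $C$ that occur below.

\begin{definition}\label{layer}
Let $\theta$ be smooth and even in $z$, defined for $t\le t_*+\ell/(a\lambda)$, with all derivatives bounded by multiples of $\langle z\rangle^{-2}$. We say that $\theta$ carries a \emph{$(\delta,N)$-layer} with time $t_*$, frequency $\lambda$ and amplitude $a\in[B^{-1},1]$ if, for some rotation $R$, the function
\[
\bt(z,t)=a^{-1}\theta\Big(\frac{Rz}\lambda,\,t_*+\frac t{a\lambda}\Big),\qquad|t|\le\ell,
\]
has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\bt=\Theta(z,t,\ash\bd(z,t))$, where $\bd$ is odd in $z$, $\Theta(z,t,\eta)$ is even in $(z,\eta)$, and
\[
|\partial_{t,z}^i\partial_\eta^l\Theta|\le B\ell^{-i}M^l\langle z/\lambda\rangle^{-2}\qquad\text{for }i+l\le N .
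\]
\item\label{P2} $|\partial^i_{t,z}\bd|\le B\ell^{1-i}$ for $1\le i\le N$. Moreover $|\nabla\bd|\le1$, with equality where $|\bd|\le\ell$, and $\nabla\bd(0,0)=e_2$.
\item\label{P3} $|\partial_t\bd+v(\bt)\cdot\nabla\bd|\le K^{-1}$ on $\{\bd=0\}$.
\item\label{P4} For $|\eta|\le\frac18\log K$,
\[
\Theta(0,0,\eta)-\Theta(0,0,0)=\eta^jG(\eta)+\sum_{i=2,4,\dots,j-2}c_i\,\sigma^{\beta-20i}\eta^i,
\]
where $\|G-1\|_{C^{20}}\le\sigma^{1/20}$ and $|G^{(l)}|\le M^{l-20}$ for $20\le l\le N$.
\end{enumerate}
The vector $(c_i)$ is the \emph{defect} of the layer. The layer is \emph{admissible} if $\max|c_i|\le1$.
\end{definition}

In words, $\bt$ varies slowly along an almost material curve, and its profile across this curve at the origin is close to $f_*$.

\begin{proposition}\label{step}
Let $\delta\in(0,\delta_0]$ and $q\in\mathbb N$. There is $N=N(q,\delta)$ with the following property. Let $N'\in\mathbb N$ and $\delta/(1+\mu/2)\le\delta'\le\delta$. Suppose that $\theta$ carries an admissible $(\delta,N)$-layer whose frequency $\lambda$ is large enough, depending on $q,\delta,\delta',N'$. Then there is a function $\theta'$, defined on a shorter time interval, which carries a $(\delta',N')$-layer and satisfies:
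\begin{enumerate}
\item $t_*<t_*'\le t_*+\lambda^{-1/2}$, $\lambda'\ge\lambda^{1+\mu}$, and $\theta'=\theta$ for $t\le t_*$;
\item $\langle z\rangle^2|\partial^l_{t,z}(\E(\theta')-\E(\theta))|\le\lambda^{-1}$ for $l\le q$;
\item $\theta'(Re_2/\lambda,t)-\theta'(0,t)\ge2^{-j}a$ for $t_*\le t\le t_*'$;
\item if $|c_i|\ge1/2$, then $c_i'$ has the sign of $c_i$ and $|c_i'|>1$.
\end{enumerate}
The new data $(t_*',\lambda',a',R',\Theta',\bd')$ depend continuously on the old ones, for locally uniform convergence of the functions and their derivatives.
\end{proposition}

The proof ends in Section~\ref{newlayer}. Until then we work in the variables of the layer. There $\E$ keeps its form, with $\nu$ replaced by
\begin{equation}\label{visc}
\bar\nu=\nu a^{-1}\lambda^{\alpha-1}\le K^{-9}.
\end{equation}
This is the only place where we use that the dissipation is supercritical.

We first regularize the layer, so that no derivatives are lost in the iteration. Put $M_0=M/\sigma$. Convolve $\Theta$ and $\bd$ with even, compactly supported kernels whose moments of orders $1,\dots,N$ vanish, at scale $K^{1/2}$ in $(z,t)$ and at scale $1/M_0$ in $\eta$. For any given $n$, if $N$ is large, this changes $\Theta,\bd,\bt,G$ and the defect by $O(K^{-n})$ in $C^n$. For $\Theta$ and $\bt$ the change also carries the weight $\langle z/\lambda\rangle^{-2}$. We keep the same names for the new functions. The derivative bounds in \ref{P1}, \ref{P2} and \ref{P4} now hold for \emph{all} orders, up to constants, with $K^{1/2}$ and $M_0$ in place of $\ell$ and $M$. For $G$ and large $l$, this follows from Taylor's formula and the bound $|\partial_\eta^{l+j}\Theta|\le C_lB\sigma^{\min(l,N)}M_0^{l+j}$.

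\subsection{Velocity generated by a layer}

Let $f(y)=\Theta(0,0,\ash y)-\Theta(0,0,0)$. With $\Lambda$ acting in one variable, define
\[
U=\Lambda^{-1}\big[(1-\kappa(y/y_0))^2\kappa(y/K^{1/10})f'\big],\qquad U_*=\Lambda^{-1}f_*' .
\]
On odd functions, $\Lambda^{-1}$ has the positive kernel $\frac1\pi\log|\frac{y+y'}{y-y'}|$, $y,y'>0$. By \ref{P4} and admissibility, $f'=(1+o(1))f_*'$ for $y_0/4\le|y|\le2K^{1/10}$. Hence, for $|y|\le K^{1/100}$,
\[
U=(1+o(1))U_*,\qquad c\min(|y|,1)\le|U|\lesssim1,\qquad|U'|\le C,\qquad U'(0)\ge c .
\]
Next define $m$, and a compactly supported even function $f_c$, by
\[
m=(1-\kappa(y/y_0))\,\kappa(y/H)\sqrt{f'/U},\qquad f_c'=m^2U .
\]
Thus $f_c$ is the part of the profile in $y_0\le|y|\le2H$. It is the only part that we shall treat as active. From \ref{P4} and the choice of $j$,
\begin{equation}\label{profile}
|U^{(l)}|+\langle y\rangle^{1/2}|m^{(l)}|\lesssim M_0^{(l-15)_+},\qquad|f'-f_c'|\lesssim H^{-1}\qquad(|y|\le K^{1/100}).
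\end{equation}

\begin{lemma}\label{velocity}
For $|z|,|t|\le K^{1/100}$ we have $\bt=\bt(0,0)+f(y)+O(K^{-1/4})$ in $C^1_{t,z}$, and
\[
v(\bt)=\big(U(y)+O(H^{-1}),\ O(K^{-1/12})\big).
\]
\end{lemma}

\begin{proof}
Since $\bd$ is odd, \ref{P2} gives $|\bd-y|\le CB|z|(|z|+|t|+1)K^{-1/2}$. Together with \ref{P1}, this proves the first claim on the larger disc $|z|\le2K^{1/10}$. Both $v(\bt)$ and $U$ vanish at the origin, so we may subtract the value of the Riesz kernel there. The region $|z'|\ge K^{1/10}$ then contributes $O(B|z|K^{-1/10})$ to each of them. In the remaining region we use the first claim. The cutoff at scale $y_0$ changes only the first component, by $O(y_0^{j-1})$.
\end{proof}

It is convenient to replace $\bd$ by $\bd+\kappa(|z|/L^3)(y-\bd)$, and to change $\Theta$ so that $\bt$ stays the same. From now on
\[
\bd=y\qquad\text{for }|z|\le L^3 .
\]
For $|t|\le K^{1/100}$, the derivative bounds of \ref{P1} and \ref{P2} hold with $L^3$ and $M_0$ in place of $\ell$ and $M$, and \ref{P3} holds with $CK^{-1/12}$.

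\subsection{The unstable wave}

We first work on the cylinder $(\chi,y)\in\T\times\R$, where $\chi$ stands for $kx$. Let $\nabla_0=(k\partial_\chi,\partial_y)$, and let $\Lambda_0$ and $v_0$ be the corresponding versions of $\Lambda$ and $v$. A small perturbation $m\omega$ of the shear obeys $\partial_t\omega=\mathcal L\omega$, where
\[
\mathcal L=-kU\partial_\chi(I-\mathcal K).
\]
Here $\mathcal K=m\Lambda_0^{-1}m$ on the harmonics $e^{in\chi}$ with $n\ne0$, and $\mathcal K=0$ for $n=0$. This evolution conserves $\mathcal Q(\omega)=\langle(I-\mathcal K)\omega,\omega\rangle$. Put $\Omega=\{y_0/2\le|y|\le3H\}$.

\begin{lemma}\label{spectral}
There are $k\in[c,C]$ and a finite rank projection $\Pi$ on $L^2(\T\times\R)$, which commutes with $\mathcal L$ and acts only on the harmonics $\pm1$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\mathcal L$ has an eigenfunction $\re(\omega_+(y)e^{i\chi})$, even in $(\chi,y)$, with eigenvalue $\sigma$. The function $\varphi=(k^2-\partial_y^2)^{-1/2}(m\omega_+)$ satisfies $\varphi(0)=1$ and $|\varphi|\le C$.
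\item $\|e^{t\mathcal L}\Pi\|\le y_0^{-C}\sigma^{-1}e^{\sigma t}$ for $t\ge0$, and $\mathcal Q(\omega)\ge y_0^C\|\omega\|^2$ on $\ker\Pi$.
\item $\Pi$ maps $W^{-1,2}$ to $W^{1,2}$ with norm at most $y_0^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the $n$-th harmonic $\mathcal K$ equals $\mathcal K_{|n|k}$, where $\mathcal K_k=m(k^2-\partial_y^2)^{-1/2}m$. As $\lambda\to\infty$, $m$ converges uniformly to $m_*=(f_*'/U_*)^{1/2}$. This function is positive for $y\ne0$ and vanishes at infinity. So $\mathcal K_k$ converges in norm to a compact operator with positive kernel. The top eigenvalue of the limit is simple and has an even positive eigenfunction. It has negative derivative in $k$ and tends to $0$ as $k\to\infty$. It tends to $\infty$ as $k\to0$, because the kernel diverges logarithmically. Let $k_*$ be the point where it equals $1$.

For $k$ near $k_*$ and $\lambda$ large, the operator $\mathcal A=I-\mathcal K_k$ is then bounded below by $c$ on odd functions, and has just one eigenvalue below $c$ on even functions. Also $I-\mathcal K_{nk}\ge c$ for $n\ge2$.

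Put $b=\sigma/k$, and consider on the even functions in $L^2(\Omega)$ the self-adjoint operator
\begin{equation}\label{evenop}
\mathcal A+b^2U^{-1}\mathcal A^{-1}U^{-1}.
\end{equation}
The second term and its derivative in $k$ are $O(\sigma^2y_0^{-2})$. Hence there is exactly one $k$ near $k_*$ for which the lowest eigenvalue of \eqref{evenop} is zero. We fix this $k$. Let $\omega_e$ be the normalized eigenfunction, and let $\omega_o=\mathcal A^{-1}U^{-1}\omega_e$, which is odd. Then
\[
U\mathcal A\omega_o=\omega_e,\qquad U\mathcal A\omega_e=-b^2\omega_o .
\]
On the first harmonic $\mathcal L=-ikU\mathcal A$. So $\mathcal L^2=\sigma^2$ on the span of $\omega_e,\omega_o$, and $\omega_e+ib\omega_o$ has eigenvalue $\sigma$. The function $\omega_e$ converges to the positive eigenfunction of the limit operator. Therefore a bounded real multiple $\omega_+$ of $\omega_e+ib\omega_o$ satisfies (a).

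Let $\Pi$ be the projection onto this span along the invariant subspace
\[
\langle\omega,U^{-1}\omega_e\rangle=\langle\omega,U^{-1}\omega_o\rangle=0 .
\]
It is well defined because $\langle\omega_e,U^{-1}\omega_o\rangle=\langle\mathcal A\omega_o,\omega_o\rangle\gtrsim1$. The identities
\[
(1+b^2U^{-2})\omega_e=\mathcal K_k\omega_e-b^2U^{-1}\mathcal K_k\omega_o,\qquad\omega_o=\mathcal K_k\omega_o+U^{-1}\omega_e
\]
give (c). On the range of $\Pi$ we have $e^{t\mathcal L}=\cosh\sigma t+\sigma^{-1}\sinh(\sigma t)\mathcal L$. Finally, if $\omega$ is even and orthogonal to $U^{-1}\omega_o$, its component orthogonal to $\omega_e$ has norm $\gtrsim y_0^2\|\omega\|$. The spectral gap of \eqref{evenop} then gives $\langle\mathcal A\omega,\omega\rangle\gtrsim y_0^4\|\omega\|^2$. This proves (b).
\end{proof}

We let the wave grow for $0\le t\le T+1$, and we localize it by a slow envelope:
\begin{equation}\label{amplitude}
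\begin{gathered}
S=\log K,\qquad T=S^2/\sigma,\qquad\ee(t)=e^{\sigma(t-T)},\\
r^2=S^2\,\ee(t)\,\kappa(8x/L),\qquad A=\frac{\sigma^2r^2}{4k^2U'(0)} .
\end{gathered}
\end{equation}
Note that $\ee$ is negligible for $t\le1$. In the rest of this section $x$ is only a parameter. We describe the wave by its level lines $y=Y+\xi(A,\chi,Y)$. Given $\xi$, this relation defines $Y$, and we set
\[
w_0=f_c(Y)-f_c(y),\qquad V=(U(y),0)+v_0(w_0),\qquad D=\partial_t+V\cdot\nabla_0 .
\]

\begin{lemma}\label{wave}
There is a function $\xi$, odd in $(\chi,Y)\in\T\times\Omega$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $|DY|\lesssim\ee/H$ on the support of $m(Y)$.
\item Each of $Y-y$ and $V-(U,0)$ equals $A$ times a first harmonic of $C^3$ norm at most $y_0^{-C}$, plus a remainder of $C^3$ norm at most $y_0^{-C}\sigma^3\ee$. The norms refer to the variables $(\sigma t,x/L,\chi,y)$. For $V$, the first harmonic is $(\partial_y,-k\partial_\chi)\re(\varphi e^{i\chi})$.
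\item In (b), each further derivative $\partial_t,L\partial_x,\partial_\chi,\sigma\partial_y$ costs $M$. For $|y|\le y_0/2$, each further derivative $\sigma^{-1}\partial_t,L\partial_x,\partial_\chi,y_0\partial_y$ of $V$ costs $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof we write $z=(\chi/k,y)$, $\dot\xi=k\partial_\chi\xi$ and $\xi'=\xi(z')$. The equation $DY=0$ says that $\partial_t\xi=V_2-V_1\dot\xi$ on the level lines. We have $V=v_0(f_c(Y))+(U_1(y),0)$, where $U_1=U-\Lambda^{-1}f_c'$ satisfies $|U_1'|\lesssim1/H$. So we may replace $U_1(Y+\xi)$ by $U_1(Y)$ with an acceptable error. We express $v_0(f_c(Y))$ as an integral over the level lines, and use $y$ for their label. The equation becomes
\begin{multline}\label{contour}
\sigma A\partial_A\xi+U\dot\xi-\Lambda_0^{-1}(f_c'\dot\xi)\\
=\frac1{2\pi}\int_{\R^2}\Big(\frac1{|z-z'+(\xi-\xi')e_2|}-\frac1{|z-z'|}\Big)(\dot\xi'-\dot\xi)f_c'(y')\,dz' .
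\end{multline}

In the Taylor expansion of the right side, the term of degree $i\ge2$ has a kernel bounded by $C|z-z'|^{-i}$, multiplied by $i$ differences. Derivatives in $z$ can be moved onto the factors $\xi$ and $f_c'$. We bound the factor with the most derivatives in $L^\infty$, and use the mean value theorem on the others for $|z-z'|\le1$. This shows that each such term is a multilinear map of norm $\lesssim y_0^{-i}$ in $C^5(\T\times\Omega)$, on trigonometric polynomials of bounded degree.

We take $\xi=\sum_{n\le3J}A^n\xi_n$, with $\xi_1=\re\big(-ik\varphi e^{i\chi}/(\sigma+ikU)\big)$. For $n\ge2$ we must solve
\[
n\sigma\xi_n+U\dot\xi_n-\Lambda_0^{-1}(f_c'\dot\xi_n)=g_n,
\]
where $g_n$ is determined by $\xi_1,\dots,\xi_{n-1}$. It contains only harmonics of order at most $n$ that have the parity of $n$. The solution is
\begin{equation}\label{xin}
\xi_n=(n\sigma+kU\partial_\chi)^{-1}\big(g_n-k\partial_\chi\Lambda_0^{-1}(m\omega_n)\big),\qquad\omega_n=-(n\sigma-\mathcal L)^{-1}(mUg_n),
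\end{equation}
and it satisfies $\omega_n=-mU\xi_n$. By Lemma~\ref{spectral}, the resolvent has norm at most $y_0^{-C}\sigma^{-2}$ for odd $n$, and at most $y_0^{-C}\sigma^{-1}$ for even $n$. On nonzero harmonics $\Lambda_0^{-1}$ gains one derivative, and $|U|\ge cy_0$ on $\Omega$. So \eqref{xin} and \eqref{profile} upgrade these bounds to $C^5$. They also show that each further derivative in $y$ costs $M_0$.

Put $p_n=\lfloor3(n-1)/2\rfloor$. If $n=n_1+\dots+n_i$ with $i\ge2$, then $\sum p_{n_l}$ is at most $p_n-2$ for odd $n$, and at most $p_n-1$ for even $n$. By induction, $\|\xi_n\|_{C^5}\lesssim y_0^{-C(2n-1)}\sigma^{-p_n}$. Now $A\lesssim\sigma^2\ee$, and $2n-p_n\ge\max(3,(n+3)/2)$ for $n\ge2$. This gives (b) and the first part of (c). It also shows that the error in \eqref{contour} is $\lesssim\sigma^J\ee$, which is (a). If $|y|\le y_0/2$, the integral over the level lines that gives $V$ is not singular. We let $\partial_y$ fall on the kernel and all other derivatives on $\xi$. This proves the second part of (c).
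\end{proof}

\subsection{Dynamics in the cat's eyes}

We use the following theorem of McCoy, Tracy and Wu \cite{MTW}, in which $K_0$ is the modified Bessel function. For $0\le b<1/\pi$, the solution of $\psi''+\psi'/r=\frac12\sinh2\psi$ with $\psi\sim2bK_0(r)$ as $r\to\infty$ satisfies
\[
\psi=-\tfrac2\pi\arcsin(\pi b)\log r+O(1)\qquad\text{as }r\to0 .
\]

\begin{lemma}\label{painleve}
For $Z\in\R$, let $\chi_Z$ be the solution of \eqref{piii} with $\chi_Z\sim ZK_0(r)$ as $r\to\infty$. Then
\[
\lim_{r\to0}r\chi_Z'(r)=-\frac4\pi\ash\frac{\pi Z}4 .
\]
\end{lemma}

\begin{proof}
For large $r$, the solution is obtained by contraction and is analytic in $Z$. For real $Z$ it extends to all $r>0$. The equation $(r\chi')'=r\sin\chi$ shows that the same is true for nearby complex $Z$, with $|\im\chi_Z|\le1+|\log r|$. So the limit, which equals $-\int_0^\infty r\sin\chi_Z\,dr$, is analytic in a neighborhood of the real axis. For $Z=4ib$ with $b>0$ small we have $\chi_Z=2i\psi$, and the formula is the theorem above. The identity theorem concludes the proof.
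\end{proof}

Let $\Phi_{t'}$ be the flow of $D$, acting on $(t,x,\chi,y)$ with $|y|\le15H$. Put $\tau=\sigma t$ and $P=kU'(0)y/\sigma$. By Lemma~\ref{wave}, trajectories satisfy
\begin{equation}\label{traj}
\frac{d\chi}{d\tau}=\frac k\sigma U(y)+O(\sigma^{1/2}),\qquad\frac{dP}{d\tau}=\frac{r^2}4\im(\varphi(y)e^{i\chi})+O(\sigma^{1/2}),\qquad\frac{dr}{d\tau}=\frac r2 .
\end{equation}
In particular $P$ changes by at most $CS^2$ along a trajectory. For $|P|\le S^{10}$ we may replace $kU/\sigma$ by $P$ and $\varphi$ by $1$. If also $r\ge10$, we use $r$ as time and $p=2P/r$ as momentum, and obtain
\begin{equation}\label{pend}
\chi'=p+O(\sigma^{1/2}),\qquad p'=\sin\chi-p/r+O(\sigma^{1/2}).
\end{equation}
All derivatives of these errors obey the same bound. By symmetry, $\chi=p=0$ is a trajectory.

We call a function or a vector field \emph{tame} if it has size $1$ and cost $1$ in the coordinates $(t,x/L,\chi,P)$. A map is tame if its differential is tame. Let $\Gamma$ be the union of the trajectories that start from $\{t=0,\ y=0\}$. For fixed $(t,x)$ it is a closed curve on the cylinder, and it equals $\{y=0\}$ for $|x|\ge L/4$. The thickness of the filament around $\Gamma$ will be
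\[
h=\exp\big(1-\sqrt{1+r^2}\big).
\]

\begin{lemma}\label{geometry}
\begin{enumerate}[label=(\alph*)]
\item The signed distance $d$ to the curves $\Gamma$ in the variables $(\chi,P)$, positive above them, is tame on a tube of width $K^{-o(1)}$.
\item Let $\mathcal V$ be the family of tame fields $X$ such that $Xd=b_1d+b_2h$ on the tube, with $b_1,b_2$ tame. If $g$ has size $1$ and cost $M$ with respect to $\mathcal V$, then so has $g\circ\Phi_{-t'}$, uniformly in $t'\ge0$. For $|y|\le y_0/4$ the same holds with cost $1$. For $|y|\ge y_0/4$, the derivatives of order $l\ge1$ of $\Phi_{\pm t'}$ in $(t,x/L,\chi,P)$ are $\lesssim M^{(l-2)_+}$.
\item Write $Dd=\gamma d$. Then $\exp\int_{t_1}^{t_2}\gamma\,dt\lesssim1$ along trajectories in $\Gamma$, for $t_1\le t_2$.
\item There is $\lambda_\Gamma=K^{1+o(1)}$ with the following property. At time $T$, at all points with $|x|+|\chi|+|P|\le K^{-2/3}$ and $\lambda_\Gamma|d|\le K^{1/4}$,
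\[
y\circ\Phi_{-T}=y_1\big(\ash(\lambda_\Gamma d)+O(\sigma^{1/3})\big),\qquad y_1:=\frac{2\sigma}{\pi kU'(0)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u_\pm=\chi\pm p$. Near the saddle, \eqref{pend} has the linear part
\[
u_+'=u_+-\frac{u_+-u_-}{2r},\qquad u_-'=-u_-+\frac{u_+-u_-}{2r}.
\]
For $r\ge10$ the cone $|u_-|\le|u_+|/2$ is strictly invariant. Let $\mathsf Q=\{|u_\pm|\le S^{-10}\}$, considered only for $r\ge10$.

\emph{Step 1. A trajectory visits $\mathsf Q$ at most once.} The energy $E=p^2/2+\cos\chi-1$ satisfies $E'=-p^2/r+O(\sigma^{1/3})$. A trajectory that leaves $\mathsf Q$ follows the unstable direction up to a fixed distance from the saddle. In doing so it loses an energy of at least $c/S$. Since $|E|\le CS^{-20}$ on $\mathsf Q$, it cannot return. The same holds for $\frac12\mathsf Q$.

\emph{Step 2. Along a segment of trajectory that avoids $\frac14\mathsf Q$, the derivative of the flow in $(\chi,P)$ has norm $e^{o(S)}$.} Denote variations by $\hat\chi,\hat P,\hat p$. While $r\le S^{-5}$, \eqref{traj} shows that $|\hat\chi|+S^2|\hat P|$ grows by a bounded factor. The range $S^{-5}\le r\le10$ lasts a time $O(\log S)$ in $\tau$, and contributes a power of $S$. Now let $r\ge10$, and fix a small $\epsilon>0$. If $|P|\ge S^5$ at some time, the whole segment belongs to case (i) below. Otherwise $E$ is almost monotone, and the segment splits into at most four parts, each of one of the following types.

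(i) \emph{Fast motion: $\varpi:=2kU/(\sigma r)$ satisfies $|\varpi|\ge1/\epsilon$.} Up to coefficients of size $O(\sigma^{1/2})$,
\[
\hat\chi'=\frac{U'(y)}{U'(0)}\,\hat p,\qquad\hat p'=\re(\varphi e^{i\chi})\hat\chi-\frac{\hat p}r .
\]
The function $b=\im(\varphi e^{i\chi})/\varpi$ is $O(\epsilon)$, and $b'=\re(\varphi e^{i\chi})+O(\epsilon)$. Hence $\epsilon^{1/2}|\hat\chi|+|\hat p-b\hat\chi|$ grows at a rate of at most $C(\epsilon^{1/2}+1/r)$.

(ii) \emph{Bounded energies with $|E|\ge\epsilon$.} Here the undamped pendulum is integrable, so its flow over a time $r_1$ has derivative at most $C_\epsilon(1+r_1)$. Choose $r_1$ with $2C_\epsilon(1+r_1)\le e^{\epsilon r_1}$. Once $r$ exceeds a constant depending on $\epsilon$, the flow of \eqref{pend} over a time $r_1$ has derivative at most $e^{\epsilon r_1}$. The total factor is at most $C_\epsilon'e^{2\epsilon S}$.

(iii) \emph{Energies with $|E|\le\epsilon$.} The energies at successive passages near the saddle differ by at least $c/S$. A passage at energy $E$ spends a time of at most $C\log(1/(|E|+S^{-20}))$ outside $\frac14\mathsf Q$. So the total time is at most
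\[
C\log S+C\sum_{1\le i\le C\epsilon S}\log(S/i)\le C\log S+CS\epsilon\log(1/\epsilon).
\]
The coefficients of the variational equation are bounded.

Since $\epsilon$ is arbitrary, Step 2 follows. The flow preserves area, so the bound also holds backward in time. The higher derivatives, and the derivatives in $t$ and $x/L$, solve the same variational equation with lower order sources. By Duhamel's formula and Lemma~\ref{wave}(c), the flow along such a segment is tame if $|y|\le y_0/3$. In general its derivatives of order $l$ are $\lesssim M^{(l-2)_+}$. This proves the last statement of (b). For $|P|\le S^{10}$ the flow is also tame as a function of $\tau$, and hence of $r\ge10$.

\emph{Step 3. Proof of (a).} At $r=10$ the curve $\Gamma$ is close, with all derivatives, to the fixed curve formed by the solutions of \eqref{piii} that are regular at $r=0$. Near the saddle it is therefore a single graph $u_-=\psi(u_+)$ through the origin, with $|\psi'|<1/2$. Elsewhere on it, $E\le-c$. As in Step 1, the points of $\Gamma$ outside $\mathsf Q$ never enter $\mathsf Q$. So for all $r\ge10$ the set $\Gamma\cap\mathsf Q$ is a single graph $u_-=\psi(r,x,u_+)$, with $|\partial_{u_+}\psi|\le1/2$.

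The function $\psi$ solves $\partial_r\psi+u_+'\partial_{u_+}\psi=u_-'$, and the characteristics of this equation leave $\mathsf Q$. After differentiation in $u_+$ or $x/L$, the highest derivative is damped at a rate of at least $1/2$. By induction $\psi$ is tame, and its derivatives in $u_+$ are bounded. A point of $\Gamma$ outside $\frac12\mathsf Q$ flows back, as in Step 2, either to $\frac12\mathsf Q$ or to $t=0$. In both places $\Gamma$ is a single tame graph. The same is then true in a ball of radius $K^{-o(1)}$ around the given point. This proves (a).

\emph{Step 4. The passage through $\mathsf Q$.} Consider a segment in $\frac12\mathsf Q$ with $r_1\le r\le r_2$. Put $d_1=u_--\psi$. This is $d$ times a tame function with tame inverse. In terms of $u_+$ and $\mathsf d=e^{r-r_1}d_1$, the equations take the form
\begin{equation}\label{passage}
u_+'=F_1(r,x,u_+,e^{r_1-r}\mathsf d),\qquad\mathsf d'=\mathsf d\,F_2(r,x,u_+,e^{r_1-r}\mathsf d).
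\end{equation}
Here $F_1,F_2$ are tame, with bounded derivatives in their last two arguments. Moreover $\partial_{u_+}F_1\ge1/2$ and $|F_2|\le2/r$. In particular $|\mathsf d|\le CS^{-8}$.

We solve the variational equations of \eqref{passage} backward from $r_2$. The term $\partial_{u_+}F_1$ has the favorable sign. All other coefficients are bounded by $C(e^{r_1-r}+1/r+|\mathsf d|)$, whose integral is $O(\log S)$. Hence $u_+$ and $d_1$ at time $r_1$ are tame functions of $r_1,r_2,x/L$ and of the values of $u_+$ and $\mathsf d$ at time $r_2$. Also $d_1(r_1)/\mathsf d(r_2)$ is tame, with tame inverse.

At time $r_2$ we have $d_1\partial_{d_1}=\mathsf d\partial_{\mathsf d}$ and $e^{-r_2}\partial_{d_1}=e^{-r_1}\partial_{\mathsf d}$. Derivatives of the factor $e^{r_2-r_1}$ produce only tame multiples of $\mathsf d\partial_{\mathsf d}$. So composition with the backward passage preserves size and cost with respect to $\mathcal V$. The maps of Step 2 do so as well, because they preserve $\Gamma$ and $h/(h\circ\Phi_{-t'})$ is tame. By Step 1, $\Phi_{-t'}$ is locally a composition of at most three such maps. This proves (b). Forward in time, the passage multiplies $d_1$ by at most $S^2e^{r_1-r_2}$, which proves (c).

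\emph{Step 5. Proof of (d).} By (b), $y\circ\Phi_{-T}$ has size $\sigma$ and cost $1$ near the origin. On the set in (d) it therefore depends only on $d$, up to an error $O(K^{-1/2})$. So it suffices to consider the points $x=0$, $(\chi,p)=(\chi_Z,\chi_Z')(S)$, with $|Z|\le2K^{1/4}$. They satisfy $(\chi,p)=Z(K_0,K_0')(S)(1+O(K^{-1}))$. Hence $\lambda_\Gamma d=-\frac\pi4Z(1+O(K^{-1/2}))$ at these points, where $\lambda_\Gamma=K^{1+o(1)}$ is defined by the derivative at $Z=0$.

We compare the backward trajectory of such a point with the exact solution $\chi_Z$. The graphs $\psi$ of the two systems both pass through the origin. By the estimate of Step 3 they differ by $\lesssim\sigma^{1/2}$ in $C^2$. So the two versions of \eqref{passage}, and their data at $r_2=S$, differ by $\lesssim\sigma^{1/2}$. By the linear estimates of Steps 4 and 2, the two trajectories differ by $\lesssim\sigma^{1/2}$ down to $t=0$. There $r$ is negligible. For the exact solution $P=r\chi_Z'/2$, and Lemma~\ref{painleve} gives (d).
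\end{proof}

\section{Control of the forces}\label{forces}

We now correct $w_0$ to a perturbation $w$ for which $\E(\bt+w)-\E(\bt)$ is smaller than any prescribed power of $K$. The unknowns are functions of $(t,z,\chi)\in[0,T+1]\times\R^2\times\T$. We solve the equation on each \emph{leaf} $\{\chi-kx=\text{const}\}$, which is a copy of $\R^2$. Accordingly,
\[
\nabla=(\nabla_1,\nabla_2)=(\partial_x+k\partial_\chi,\partial_y),
\]
and $v$ and $\Lambda^\alpha$ act along the leaves. In the end we keep only the leaf $\chi=kx$.

\subsection{Regularity along two curves}

Our functions will be smooth along the old curve $\{\bd=0\}$ and along the new curve $\Gamma$. Put $L_1=LH/\sigma$, and for a vector field $X$ define
\[
\overline X=X-(X\bd)\,\bar\nn,\qquad\text{where}\qquad\bar\nn=\kappa(\bd/L_1)\,|\nabla\bd|^{-2}\,\nabla\bd\cdot\nabla .
\]
Consider the family
\[
\mathcal X_0=\big\{\overline{\partial_t},\ \overline{L\partial_x},\ \overline{L\partial_y},\ \partial_\chi,\ \sigma\langle\bd/H\rangle\bar\nn\big\}
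\]
and the box $\Bx=\{|x|\le2L,\ |y|\le3H\}$. On $5\Bx$, the family is equivalent to $\{\partial_t,L\partial_x,\partial_\chi,\partial_P\}$.

Fix a tame field $\nn$, tangent to the leaves, with $\nn d=1$ near $\Gamma\cap\{|x|\le3L/2\}$. We take it supported in the tube of Lemma~\ref{geometry} and in $|x|\le2L$. To obtain it, normalize $k^{-1}\partial_\chi d\,\nabla_1+\partial_Pd\,\partial_P$ and multiply by even cutoffs. The \emph{basic fields} are
\[
X-(Xd)\nn\quad(X\in\mathcal X_0),\qquad d\,\nn,\qquad h\,\nn .
\]
On $5\Bx$ they generate $\mathcal V$.

\begin{definition}
We write $g\in\mathcal C$ if $g$ has size $K^n$, for some fixed $n$, and cost $M$ with respect to the basic fields, and if $\partial_\chi g$ is negligible outside $(1+\epsilon)\Bx$ for every fixed $\epsilon>0$. With the weight
\[
\rho=\big(\langle\bd/H\rangle^{-1}+\sigma/L\big)^{-1},
\]
we write $g\in\mathcal W$ if $\ee^{-1}\rho\langle z/\lambda\rangle^2g\in\mathcal C$, and we denote the supremum norm of this product by $\|g\|$. Finally, $\mathcal C_\Gamma$ consists of the restrictions to $\Gamma$ of functions in $\mathcal C$ that vanish on $\Gamma\cap\{|x|\ge L\}$. Its supremum norm is $|\cdot|_\Gamma$.
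\end{definition}

The class $\mathcal C$ is an algebra and is closed under $\partial_t$ and $\nabla$. We have $\bt\in\mathcal C$ and $w_0\in\mathcal W$, with $\|w_0\|\le1$. The Landau--Kolmogorov inequality along the integral curves of a basic field gives
\begin{equation}\label{interp}
|X_1\cdots X_lg|\lesssim M^l\sup|g|\qquad\text{for }g\in\mathcal C .
\end{equation}
So the exponent $n$ plays no role, and only supremum norms have to be estimated. An ordinary derivative costs at most $K^2$.

We extend each $\zeta\in\mathcal C_\Gamma$ to the tube so that it is constant along $\nn$. The extension has cost $M$ for \emph{all} tame fields. If $|\zeta|_\Gamma\le H^{-1/2}$, then
\[
\Xi=\mathrm{id}+\zeta\nn
\]
is a diffeomorphism of each leaf. We put $\tilde v(g)=v(g\circ\Xi^{-1})\circ\Xi$, and define $\tilde\Lambda^\alpha$ in the same way.

\begin{lemma}\label{singular}
Let $g\in\mathcal W$ and $|\zeta|_\Gamma\le H^{-1/2}$.
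\begin{enumerate}[label=(\alph*)]
\item $\ee^{-1}\tilde v(g)\in\mathcal C$ and $|\tilde v(g)|\lesssim\ee\|g\|$.
\item $|\tilde v(g)\cdot\nabla\bd|\lesssim\ee L^{-1/2}\|g\|$ outside $2\Bx$.
\item $\tilde\Lambda^\alpha g\in\mathcal W$ and $\|\tilde\Lambda^\alpha g\|\lesssim K^3\|g\|$.
\item For the difference of the operators given by $\zeta_1$ and $\zeta_2$, the same bounds hold with the extra factor $M^2|\zeta_1-\zeta_2|_\Gamma$.
\item If $g$ is supported in $5\Bx\cap\{|y|\ge y_0/4\}$, then $|v(g)-v_0(g)|\lesssim\ee L^{-1/2}\|g\|$.
\end{enumerate}
Moreover, $v(\bt)$ and $v(w_0)$ have size $B$ and cost $M$ with respect to $\mathcal X_0$.
\end{lemma}

\begin{proof}
Every basic field has the form $X=X^z\cdot\nabla+b_1\partial_\chi+b_2\partial_t$, with constant $b_1,b_2$. For basic fields $X_i$, the functions $X_1\cdots X_l\Xi$ have Lipschitz constant $\lesssim M^l$ on the leaves. If $\mathsf k$ is the Riesz kernel, then
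\[
\tilde v(g)(z)=\mathrm{p.v.}\int\mathsf k(\Xi z-\Xi z')\,g(z')\det\nabla\Xi(z')\,dz' .
\]
We apply basic fields and integrate by parts in $z'$. The result is a sum of integrals with kernels
\begin{equation}\label{kernels}
\nabla^i\mathsf k(\Xi z-\Xi z')\prod_{n=1}^i\big(\mathsf c_n(z)-\mathsf c_n(z')\big),\qquad\mathsf c_n=X\cdots X\,\Xi .
\end{equation}
They act on products of basic derivatives of $g$, $\det\nabla\Xi$ and $\dv X^z$. The kernels are bounded by $|z-z'|^{-2}$ times the product of the Lipschitz constants, and they are odd to leading order. So distances below a large negative power of $K$ contribute as little as we wish. By the decay of $g$, so do distances above a large power of $K$. The distances in between give a factor $\log K$. This proves the bounds in (a), and the last statement of the lemma.

To check the condition on $\partial_\chi$, add to the basic fields the fields $H\varsigma\overline{\nabla_1}$. Here $\varsigma$ is any fixed smooth function of $(x/L,y/H)$ that vanishes near $\Bx$ and equals $1$ outside a bounded set. These fields have the form and the Lipschitz bounds used above, and
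\[
H\varsigma\,\overline{\nabla_1}=(H/L)\,\varsigma\,\overline{L\partial_x}+Hk\varsigma\,\partial_\chi .
\]
So $g$ has cost $M$ for the enlarged family, and hence so has $\tilde v(g)$. Where $\varsigma=1$, each $\partial_\chi$ then gains a factor $M/H$. Thus $\partial_\chi\tilde v(g)$ is negligible there.

For (b), split the kernel of $\Lambda^{-1}$ with the cutoff $\kappa(|z-z'|/L)$. The average of $1/\rho$ over any disc of radius $L$ is $\lesssim H/L$. So the far part contributes a velocity $\lesssim\ee\|g\|H/L$. The near part has a stream function in $\ee\,\mathcal C$ of size $\ee H\|g\|$. Outside $2\Bx$, $\partial_\chi$ is negligible, so by \eqref{interp} a derivative along a level line of $\bd$ costs $M/L$. This proves (b).

Part (c) follows as (a) does, from the formula for $\Lambda^\alpha$ in terms of differences. For (d), differentiate along the segment from $\zeta_1$ to $\zeta_2$. This again produces kernels of the form \eqref{kernels}. For (e), take the Fourier transform in $(x,\chi,y)$, with dual variables $(\xi_1,n,\xi_2)$. The transform of $g$ is $\lesssim\ee LH\|g\|$, and it decays rapidly beyond $|\xi_1|\lesssim M/L$, $|n|\lesssim M$, $|\xi_2|\lesssim M/\sigma$. The two symbols differ by at most $C\min(1,|\xi_1/\xi_2|)$. The difference is therefore $\lesssim\ee M^3HL^{-1}\|g\|$.
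\end{proof}

\subsection{The linearized equation}

Let $\kappa_\Bx=\kappa(x/4L)\kappa(y/6H)$. This function equals $1$ on $2\Bx$ and is supported in $4\Bx$. The principal part of the linearized equation is
\[
\mathcal P\vartheta=\overline{\partial_t}\vartheta+\kappa_\Bx V\cdot\nabla_0\vartheta+\kappa_\Bx\,v(\vartheta)\cdot\nabla_0f_c(Y).
\]

\begin{lemma}\label{linear}
\begin{enumerate}[label=(\alph*)]
\item For $g\in\mathcal C_\Gamma$ there is $\zeta\in\mathcal C_\Gamma$ with $(D-\gamma)\zeta=g$ on $\Gamma$ and $|\zeta|_\Gamma\lesssim M|g|_\Gamma$.
\item For $g\in\mathcal W$ there is $\vartheta\in\mathcal W$ with $\|\vartheta\|\lesssim M^C\|g\|$ and $\|\mathcal P\vartheta-g\|\lesssim M^CH^{-1}\|g\|$.
\end{enumerate}
Both solutions are linear in $g$ and vanish at $t=0$.
\end{lemma}

\begin{proof}
For (a), integrate along trajectories and use Lemma~\ref{geometry}(b),(c). Here and below, time derivatives are recovered from the equation. We prove (b) in three steps.

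\emph{Step 1. Transport.} Integrate $\kappa_\Bx g$ along $D$, and integrate the $\chi$-average of $(1-\kappa_\Bx)g$ along $\overline{\partial_t}$. Call the sum $\vartheta_1$. The first integral lies in $\mathcal W$ by Lemma~\ref{geometry}(b). Here we also use that, outside $\Bx$, the field $V$ is horizontal and independent of $\chi$ up to negligible terms. The flow of $\overline{\partial_t}$ fixes $5\Bx$ and preserves $\bd$ where $|\bd|\le L_1$. It moves points by $O(BT)\ll L$, through a map that is smooth on the scale $L$. So the second integral lies in $\mathcal W$ as well. We obtain $\|\vartheta_1\|\lesssim T\|g\|$, and $(\overline{\partial_t}+\kappa_\Bx V\cdot\nabla_0)\vartheta_1-g$ is negligible in $\mathcal W$.

We take $\vartheta=\vartheta_1+m(Y)\omega$. For each fixed $x$, the function $\omega$ solves on the cylinder
\begin{equation}\label{omega}
D\omega+\mathcal T\omega=g_1,\qquad\omega|_{t=0}=0,
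\end{equation}
where
\[
\mathcal T\omega=(mU)(Y)\,\nabla_0Y\cdot v_0(m(Y)\omega),\qquad g_1=-\kappa_\Bx\,(mU)(Y)\,\nabla_0Y\cdot v(\vartheta_1).
\]
Note that $\omega$ is supported in $y\in\Omega$. Since $\|m\|_{L^2}\lesssim1$, we have $\|g_1\|_{L^2}\lesssim\ee T\|g\|$.

\emph{Step 2. The $L^2$ estimate.} By Lemma~\ref{wave}(b), equation \eqref{omega} reads
\[
\partial_t\omega=(\mathcal L+\mathcal L_1+\mathcal L_2)\omega+g_1 .
\]
Each $\mathcal L_i$ is a divergence-free transport term plus a bounded operator. The sizes of $\mathcal L_1$ and $\mathcal L_2$ are at most $y_0^{-C}\sigma^2$ and $y_0^{-C}\sigma^3$. The operator $\mathcal L_1$ changes the parity of the harmonics, so $\Pi\mathcal L_1\Pi=0$. Put
\[
\mathsf a=\sup_t\frac{\|\Pi\omega\|_{L^2}}\ee,\qquad\mathsf b=\sup_t\frac{\mathcal Q(\omega-\Pi\omega)^{1/2}}\ee,\qquad\mathsf g=\sup_t\frac{\|g_1\|_{L^2}}\ee .
\]
When we differentiate $\mathcal Q(\omega-\Pi\omega)$ in time, $\mathcal L$ drops out. The transport terms lose no derivative, because they are skew-adjoint and because $\mathcal K$ and $\Pi$ gain one derivative. For $\Pi\omega$ we use Duhamel's formula. With Lemma~\ref{spectral}, this gives
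\[
\mathsf b\le y_0^{-C}T\big(\sigma^2(\mathsf a+\mathsf b)+\mathsf g\big),\qquad\mathsf a\le y_0^{-C}\sigma^{-1}T\big(\sigma^2\mathsf b+\sigma^3\mathsf a+\mathsf g\big).
\]
Since $T\lesssim1/\sigma$, the first inequality yields $\mathsf b\le y_0^{-C}(\sigma\mathsf a+\mathsf g/\sigma)$. The second then yields $\mathsf a\le y_0^{-C}(\sigma\mathsf a+\mathsf g/\sigma^2)$. We conclude that
\begin{equation}\label{l2}
\|\omega\|_{L^2}\le\sigma^{-3}\,\ee\,\mathsf g .
\end{equation}

\emph{Step 3. Derivatives.} On $y_0/4\le|y|\le4H$, push the fields $L\partial_x,\partial_\chi,\partial_P$ forward from $t=0$ by the flow. The resulting fields commute with $D$. By Lemma~\ref{geometry}(b), together with $D$ they form a frame equivalent to $\{\partial_t,L\partial_x,\partial_\chi,\partial_P\}$. Their coefficients have Euclidean Lipschitz constants $\lesssim\sigma^{-1}$.

The commutator of $\mathcal T$ with $l\ge1$ of these fields is a sum of Calder\'on commutators, with kernels as in \eqref{kernels}. Such an operator is bounded on $L^2$ by a constant times the product of the Lipschitz constants \cite{CM}. On the cylinder, the distant periods add a factor $\log H$. So the commutator has norm $\lesssim\sigma^{-1}M^{l-1}$. We apply \eqref{l2} to the differentiated equation. Since $\sigma^{-4}\le M$, induction shows that each derivative costs $M$ in $L^2$. By Sobolev's inequality, $|\omega|\lesssim M^C\ee\|g\|$, with cost $M$.

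For $|x|\ge2L$ the coefficients of \eqref{omega} do not depend on $\chi$. Hence $m(Y)\omega\in\mathcal W$. Finally, $f_c'=m^2U$, so that up to negligible terms
\[
\mathcal P\vartheta-g=\omega\,D(m(Y))+(\kappa_\Bx v-v_0)(m(Y)\omega)\cdot\nabla_0f_c(Y).
\]
Where $\kappa_\Bx\ne1$, the term containing $v_0$ is negligible. Lemmas~\ref{wave}(a) and \ref{singular}(e) finish the proof.
\end{proof}

\subsection{The nonlinear equation}

We look for $w$ in the form
\[
w=W\circ\Xi^{-1},\qquad W=w_0+\vartheta .
\]
Note that $\Xi$ is the identity on the support of $w_0$. The material derivative of $\bt+w$, pulled back by $\Xi$, is
\[
\tilde D=\partial_t+\tilde V\cdot\nabla,\qquad\tilde V=(\nabla\Xi)^{-1}\big(v(\bt)\circ\Xi+\tilde v(W)-\partial_t\Xi\big).
\]
The error that we must make small is
\[
\mathcal R=\big(\E(\bt+w)-\E(\bt)\big)\circ\Xi=\tilde DW+\tilde v(W)\cdot(\nabla\bt)\circ\Xi+\bar\nu\tilde\Lambda^\alpha W .
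\]
We also want $\tilde D$ to be tangent to $\Gamma$ wherever the filament is thin. So we define on $\Gamma$
\[
\mathcal G=\kappa(2x/L)\big(\tilde Dd+(D-\gamma)\zeta\big)-(D-\gamma)\zeta .
\]
Then $\mathcal G\in\mathcal C_\Gamma$, and $\mathcal G=\tilde Dd$ for $|x|\le L/2$. On $2\Bx$ we put $\mathcal Z=\tilde D-D-\mathcal G\nn$.

\begin{lemma}\label{nonlinear}
For every $n$ there are $\vartheta\in\mathcal W$ and $\zeta\in\mathcal C_\Gamma$, vanishing at $t=0$, such that
\[
\|\vartheta\|+|\zeta|_\Gamma\le H^{-3/4},\qquad\|\mathcal R\|+|\mathcal G|_\Gamma\le K^{-n}
\]
for large $\lambda$. Moreover, $|\mathcal Zg|\lesssim H^{-2/3}\sup|g|$ on $2\Bx$ for $g\in\mathcal C$.
\end{lemma}

\begin{proof}
We work on the ball $\|\vartheta\|+|\zeta|_\Gamma\le H^{-1/2}$. Call a term \emph{small} if its norm at $(\vartheta,\zeta)=0$ is $\lesssim M^CH^{-1}$ and its Lipschitz constant on this ball is $\lesssim M^CH^{-1/2}$. We claim that
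\begin{align}
\mathcal G&=-(D-\gamma)\zeta+\kappa(2x/L)\,v(\vartheta)\cdot\nabla d+\text{small},\label{Gsmall}\\
\mathcal R-\mathcal G\,\nn W&=\mathcal P\vartheta+\text{small}.\label{Rsmall}
\end{align}
The dissipative term is small by \eqref{visc} and Lemma~\ref{singular}(c),(d). We omit it below.

\emph{Step 1. Proof of \eqref{Gsmall}.} By Lemmas~\ref{velocity} and \ref{singular}(e), on $4\Bx$ we have
\begin{equation}\label{Vclose}
v(\bt)+v(w_0)=V+O(H^{-1}).
\end{equation}
Both sides have cost $M$ for all tame fields, so we can expand their composition with $\Xi$. We also have $\partial_t+V\cdot\nabla=D+V_1\partial_x$, and $\partial_x$ costs $M/L$ on $d$ and $\zeta$. Hence
\[
\tilde Dd=Dd+v(\vartheta)\cdot\nabla d-[D,\zeta\nn]d+\text{small}.
\]
On $\Gamma$ we have $Dd=0$ and $[D,\zeta\nn]d=(D-\gamma)\zeta$. This proves \eqref{Gsmall}.

\emph{Step 2. The field $\mathcal Z$.} Put $\epsilon=H^{-1}+\|\vartheta\|+|\zeta|_\Gamma$. By \eqref{Vclose}, the field $\mathcal Z-(\mathcal Zd)\nn$ is a combination of basic fields with coefficients $\lesssim M^C\epsilon$. Also $|\mathcal Zd|\lesssim M^C\epsilon$. We claim that $|\nn(\mathcal Zd)|\lesssim M^C\epsilon$.

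The only part of $\mathcal Z$ that is not smooth across $\Gamma$ is $\mathbf u=(\nabla\Xi)^{-1}\tilde v(\vartheta)$. It satisfies $\dv(\mathbf u\det\nabla\Xi)=0$, so that $|\dv\mathbf u|\lesssim M^C\epsilon$. On the other hand,
\[
\dv\mathbf u=\sum_i\big(\nabla_i-(\nabla_id)\nn\big)\mathbf u_i+(\nn\mathbf u)\cdot\nabla d,
\]
and the sum is $\lesssim M^C\epsilon$ by \eqref{interp}. This proves the claim.

Now $\mathcal Zd=0$ on $\Gamma\cap\{|x|\le L/2\}$, and $h=1$ for $|x|\ge L/4$. Therefore $|\mathcal Zd|\lesssim M^C\epsilon(|d|+h)$. Since $d\nn$ and $h\nn$ are basic,
\begin{equation}\label{Zbound}
|\mathcal Zg|\lesssim M^C\epsilon\sup|g|\qquad\text{on }2\Bx,\text{ for }g\in\mathcal C .
\end{equation}
The same proof applies with the weight $\ee$. It also applies to the difference of two fields $\mathcal Z$, with $\epsilon$ replaced by the distance between their arguments.

\emph{Step 3. Proof of \eqref{Rsmall} in $2\Bx$.} Here $(\tilde D-\mathcal G\nn)\vartheta=D\vartheta+\mathcal Z\vartheta$, and $\mathcal Z\vartheta$ is small by Step 2. By \eqref{profile} and Lemma~\ref{velocity}, $|\nabla(\bt-f_c)|\lesssim H^{-1}$. So we may replace $\bt$ by $f_c$ in the second term of $\mathcal R$. On the supports of $w_0$ and $f_c'$ we have $\Xi=\mathrm{id}$ and $\nn=0$. Using \eqref{Vclose} and Lemma~\ref{singular}(d),(e), we find
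\[
\mathcal R-\mathcal G\nn W=\big[Dw_0+v_0(w_0)\cdot\nabla_0f_c\big]+\big[D\vartheta+v(\vartheta)\cdot\nabla_0(f_c+w_0)\big]+\text{small}.
\]
The first bracket equals $Df_c(Y)$, which is small by Lemma~\ref{wave}(a). The second equals $\mathcal P\vartheta$.

\emph{Step 4. Proof of \eqref{Rsmall} outside $2\Bx$.} Here $w_0=0$, $\Xi=\mathrm{id}$, and derivatives in $\chi$ are negligible. By Lemma~\ref{singular}(b), $\mathcal P\vartheta=\overline{\partial_t}\vartheta+\text{small}$. Next,
\[
\tilde v(W)\cdot\nabla\bt=\tilde v(W)\cdot\nabla_z\Theta+\langle\bd\rangle^{-1}\partial_\eta\Theta\;\tilde v(W)\cdot\nabla\bd .
\]
Since $\rho\le\min(\langle\bd\rangle,L/\sigma)$, the norm of this term is $\lesssim BM_0L^{-1/2}\|W\|$. So it is small. Finally,
\[
\tilde D\vartheta=\overline{\partial_t}\vartheta+\overline{\tilde V\cdot\nabla}\,\vartheta+(\partial_t\bd+\tilde V\cdot\nabla\bd)\,\bar\nn\vartheta .
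\]
The second term has norm $\lesssim BML^{-1}\|\vartheta\|$. In the third, $\bar\nn$ costs at most $MH/(\sigma\langle\bd\rangle)$. It therefore suffices to show that the coefficient is $\lesssim L^{-1/2}\langle\bd\rangle$ for $|\bd|\le2L_1$. For $\tilde v(W)\cdot\nabla\bd$ this is Lemma~\ref{singular}(b). For $\partial_t\bd+v(\bt)\cdot\nabla\bd$ it holds on $\{\bd=0\}$ by \ref{P3}. As in Step 2, $\dv v(\bt)=0$ bounds the normal derivative of this function by the tangential derivatives of $v(\bt)$ and the second derivatives of $\bd$. These contribute $\lesssim BM/L$. This proves \eqref{Rsmall}.

\emph{Step 5. Iteration.} The linear part of \eqref{Gsmall}--\eqref{Rsmall} is triangular. By Lemma~\ref{linear}, it has an approximate right inverse of norm $\lesssim M^C$, with an error of norm $\lesssim M^CH^{-1}$. Starting from $(\vartheta,\zeta)=0$, we repeatedly subtract this right inverse applied to $(\mathcal R-\mathcal G\nn W,\mathcal G)$. The first residual is $\lesssim M^CH^{-1}$, and each iteration multiplies it by $\lesssim M^CH^{-1/2}$. The iterates stay in the ball of radius $H^{-3/4}$. After a number of iterations that depends only on $n$ and $\delta$, the residual is below $K^{-n-3}$. Since $\|\nn W\|\le K^2$, this gives the bound on $\mathcal R$. The last statement is \eqref{Zbound}.
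\end{proof}

\section{The result}\label{result}

\subsection{The new layer}\label{newlayer}

\begin{proof}[Proof of Proposition~\ref{step}]
Take $w$ from Lemma~\ref{nonlinear}, with $n$ large in terms of $q$ and $\mu$, and restrict it to the leaf $\chi=kx$. Every step of the construction respects the symmetry $(z,\chi)\mapsto(-z,-\chi)$. So $w$ is even, and $\Xi$ fixes the origin.

In the variables of the old layer, let $\theta'$ be the original function for $t\le0$, and let it be $\bt+w$ for $t\ge1$. Recall that $\bt$ is the regularized layer. On $0\le t\le1$ we interpolate with a cutoff in time. There $w$ is negligible, and the regularization error is an arbitrarily small power of $K$. For $t\ge1$ we use in addition Lemma~\ref{nonlinear} and \eqref{interp}. Returning to the original variables costs a power of $K$ that depends only on $q$ and $\mu$. This proves (2), provided $n$ and $N$ are large. Statement (3) follows from Lemma~\ref{velocity}, since $w=o(1)$ and $f(1)=(\ash1)^j+o(1)$. It remains to exhibit the new layer, which we place at time $t=T$.

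\emph{Step 1. The new scales.} Let $\Gamma_t'$ be the curve $\Xi(\Gamma)$ in the leaf $\chi=kx$. Let $e'$ be its upward unit normal at the origin at time $T$. Define
\[
\lambda_1=\lambda_\Gamma\,|\nabla(d\circ\Xi^{-1})(0,T)|,\qquad\lambda'=\lambda\lambda_1,\qquad a'=a\,y_1^j\,G(0),
\]
and let $R'$ be the rotation that maps $e_2$ to $Re'$. The slope of $\Gamma$ at the origin in the variables $(\chi,P)$ is $O(S)$. So $\lambda_1=K^{1+o(1)}/\sigma$, and (1) follows. For the new parameters \eqref{param} we get
\begin{equation}\label{newparam}
K^{1+\mu}\le K'\le K^{1.11},\qquad\sigma^{1.11}\le\sigma'\le\sigma^{1+\mu/3},\qquad B'\ge B\sigma^{-30j}.
\end{equation}
In particular $1/B'\le a'\le1$. The new time window is contained in $|t-T|\le K^{-1/5}$.

\emph{Step 2. Properties \ref{P1}--\ref{P3}.} For $|x|\le L/2$, the normal velocity of $\Gamma_t'$ differs from that of the fluid by $O(K^{1-n})$, because $\mathcal G=\tilde Dd$ there. For $|x|\ge L/4+1$, the function $\theta'$ and its velocity have size $B$, and all ordinary derivatives cost at most $L$. For $|x|\ge L/3$, we replace $\Gamma'_t$ by the image of $\Gamma'_T$ under the flow of $v(\theta')$. On the overlap the two curves are graphs that differ by $O(K^{2-n})$, and we glue them with a cutoff.

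Let $d'$ be the Euclidean signed distance to the resulting curve. It is smooth for $|d'|\le10/H$. Let $\bd'=\lambda_1d'$ for $|d'|\le4/H$, and continue it as a monotone odd function of $d'$, with slope at most $\lambda_1$, that is constant for $|d'|\ge8/H$. Then \ref{P3} holds. In the old variables $|\partial_td'|\lesssim B$, and each further derivative costs at most $L$. In the new variables this cost becomes at most $K^{-0.99}\ll1/\ell'$. This gives \ref{P2}.

Write $\theta'=(1-\kappa(Hd'))\theta'+\kappa(Hd')\theta'$. The first part is a function of $(z,t)$ with cost $L$. We express the second part as a function of $t$, of the nearest point on $\Gamma_t'$, and of $\eta=\ash\bd'$, and we multiply it by $\kappa(Hd'/2)$. Derivatives at fixed $\eta$ are tangent to $\Gamma'$, and cost at most $L$. Next,
\[
\partial_\eta=\big((d')^2+\lambda_1^{-2}\big)^{1/2}\partial_{d'},\qquad\lambda_1^{-1}|\nabla d|\lesssim h .
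\]
So near the filament $\partial_\eta$, pulled back by $\Xi$, is a combination of basic fields with coefficients $\lesssim1$, and it costs $M$. Elsewhere it costs less, since the tube has width $O(1/H)$. After rescaling, the bounds \eqref{newparam} absorb the factor $a/a'$ and all factors $K^{o(1)}$. This gives \ref{P1} for any fixed $N'$, if $\lambda$ is large.

\emph{Step 3. The new profile.} Let $\Upsilon_0$ solve $D\Upsilon_0=0$ with initial value $\kappa(x/L)\kappa(10y/y_0)\,y$. Put
\[
\Upsilon=\sum_{i\le i_0}(-D^{-1}\mathcal Z)^i\,\Upsilon_0,
\]
where $D^{-1}$ is integration along trajectories from $t=0$, and $i_0$ is large. By Lemmas~\ref{geometry}(b) and \ref{nonlinear}, we have $\Upsilon\in\mathcal C$, $|\Upsilon-\Upsilon_0|\le H^{-1/2}$ and $|\tilde D\Upsilon|\le K^{-1}$. By Lemma~\ref{velocity} and \eqref{visc}, on $\Bx$,
\[
\tilde D\big((\bt+w)\circ\Xi\big)=\big(\partial_t\bt+v(\bt)\cdot\nabla\bt-\bar\nu\Lambda^\alpha w\big)\circ\Xi+\mathcal R=O(K^{-1/13}).
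\]
The trajectories of $\tilde D$ that end near the origin stay in the region $|x|\lesssim T$, $|y|\lesssim\sigma$. Integrating along them, we get
\begin{equation}\label{transported}
(\bt+w)\circ\Xi=\bt(0,0)+f(\Upsilon)+O(K^{-1/20}).
\end{equation}

For $|\eta|\le\frac15\log K$, define the odd function
\[
g(\eta)=y_1^{-1}\ash\Upsilon\big(\Xi^{-1}(\lambda_1^{-1}e'\sinh\eta),\,T\big).
\]
If we replace $\Upsilon$ by $\Upsilon_0$, Lemma~\ref{geometry}(d) gives $g=\eta+O(\sigma^{1/3})$. In that case the derivatives in $\eta$ cost $1$ by Lemma~\ref{geometry}(b), so by interpolation all derivatives of $g-\eta$ are $\lesssim\sigma^{1/3}$. The difference $\Upsilon-\Upsilon_0$ has size $H^{-1/2}$ and cost $M$. Therefore
\begin{equation}\label{gbound}
|\partial_\eta^l(g-\eta)|\lesssim\sigma^{1/3}M^{(l-21)_+}\qquad\text{for all }l\ge0 .
\end{equation}
By \eqref{transported} and \ref{P4},
\begin{equation}\label{newprofile}
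\Theta'(0,0,\eta)-\Theta'(0,0,0)=g^j\,\frac{G(y_1g)}{G(0)}+\sum_i\frac{c_i\,\sigma^{\beta-20i}\,y_1^{i-j}}{G(0)}\,g^i+O(K^{-1/30}).
\end{equation}
The error is even and has cost $M$ in $\eta$.

The first term on the right of \eqref{newprofile} vanishes to order $j$. The other terms have size $\sigma^{\beta-21j}$. Their Taylor remainders of order $j$, divided by $\eta^j$, thus have size $\sigma^{\beta-31j}$ and cost $M$. Using \eqref{gbound} and $y_1M_0\le CM$, we obtain
\[
|\partial_\eta^l(G'-1)|\lesssim\sigma^{1/3}M^{(l-20)_+},
\]
where $G'$ denotes the function $G$ of the new layer. By \eqref{newparam}, this gives \ref{P4}.

\emph{Step 4. The new defect.} By \eqref{gbound}, the coefficient of $\eta^i$ in $g^l$ is $1+o(1)$ if $l=i$, and it is $\lesssim M^{i-l}$ if $l<i$. In \eqref{newprofile}, the contribution of an index $l<i$ to this coefficient is therefore $\lesssim\sigma^{9(i-l)}\sigma^{\beta-20i}y_1^{i-j}$. Hence
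\[
c_i'=(\sigma/\sigma')^{\beta-20i}\,y_1^{i-j}\,\big(c_i+o(1)\big).
\]
The prefactor is positive and tends to infinity. This proves (4).

Finally, the construction consists of a fixed finite number of operations: convolutions, cutoffs, singular integrals, flows of smooth fields, linear equations, and the choice of the simple zero $k$. The tube in Lemma~\ref{geometry} can be given a width that is a continuous function of $K$ alone. Each operation is continuous in the data, and so is the new layer.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}
\textbf{The first layer.} Take a large frequency $\lambda_0$, and let $K,\sigma$ correspond to $(\lambda_0,\delta_0)$. For $c\in[-1,1]^{j/2-1}$, put $a=1$, $t_*=1$, $\bd=y$ and
\[
\Theta=\kappa(x/\lambda_0)\,\kappa(y/\lambda_0)\,\kappa(K^{-1}\sinh\eta)\Big(\eta^j+\sum_ic_i\sigma^{\beta-20i}\eta^i\Big).
\]
Then $\bt$ is supported in $|y|\le2K$, so $|\partial_x\Lambda^{-1}\bt|\lesssim K/\lambda_0\le K^{-9}$. This gives \ref{P3}, and the other properties are clear. Let $\theta_0$ be the corresponding stationary function in the original variables, multiplied by a cutoff in time that vanishes for $t\le1/4$ and equals $1$ for $t\ge1/2$. For any fixed $N$ and large $\lambda_0$, it carries an admissible $(\delta_0,N)$-layer with defect $c$.

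\textbf{The parameters.} For $q\ge0$ let $\delta_q=\delta_0(1+\mu/2)^{-q}$ and $N_q=N(q,\delta_q)$. Above some threshold for the frequency, Proposition~\ref{step} turns an admissible $(\delta_q,N_q)$-layer into a $(\delta_q,N_q)$-layer or a $(\delta_{q+1},N_{q+1})$-layer, as we prefer. We take $\lambda_0$ above the threshold for $q=0$. After $n$ steps the frequency satisfies $\lambda_n\ge\lambda_0^{(1+\mu)^n}$. So there is a sequence $q(n)\to\infty$, with $q(0)=0$ and increments $0$ or $1$, such that the $n$-th step can be performed with $q=q(n)$ whenever the $n$-th layer is admissible. This sequence does not depend on $c$.

\textbf{The choice of $c$.} Write $c^n(c)$ for the defect of the $n$-th layer, and $|\cdot|$ for the maximum norm. Let $\mathcal O_0$ be the open cube. Suppose that $\mathcal O_n$ is open, that the layers up to the $n$-th are admissible on $\overline{\mathcal O_n}$, that $|c^n|=1$ on $\partial\mathcal O_n$, and that $\deg(c^n,\mathcal O_n,0)=1$. This holds for $n=0$.

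Then $c^{n+1}$ is defined and continuous on $\overline{\mathcal O_n}$. By Proposition~\ref{step}(4), on $\partial\mathcal O_n$ we have $|c^{n+1}|>1$, and the segment from $c^n$ to $c^{n+1}$ avoids $0$. By homotopy invariance and excision, the set
\[
\mathcal O_{n+1}=\{c\in\mathcal O_n:|c^{n+1}|<1\}
\]
has the same properties at level $n+1$. In particular it is not empty. We fix $c\in\bigcap_n\overline{\mathcal O_n}$. For this $c$ the construction never stops. It yields functions $\theta_n$, with times $t_n\nearrow T_*\le5/4$, frequencies $\lambda_n$ and amplitudes $a_n$.

\textbf{Regularity of the solution and of the force.} Define $\theta=\theta_n$ for $t\le t_n$. This is consistent by Proposition~\ref{step}(1). The function $\theta$ is smooth for $t<T_*$, and on compact time intervals its derivatives are $O(\langle z\rangle^{-2})$. Put $F=\E(\theta)$. For $t<T_*$,
\[
F=\E(\theta_0)+\sum_{n\ge0}\big(\E(\theta_{n+1})-\E(\theta_n)\big).
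\]
All derivatives of each term are $O(\langle z\rangle^{-2})$ on $[0,T_*]$. For fixed $l$, the derivatives of order $l$ of the $n$-th term are at most $\lambda_n^{-1}\langle z\rangle^{-2}$ once $q(n)\ge l$. So the series converges on $[0,T_*]$ with all weighted derivatives. By Borel's lemma, $F$ extends smoothly past $T_*$ with the same kind of bounds, and we may take it to vanish for $t\ge T_*+1$. Since $\theta=0$ for $t\le1/4$, a translation in time makes $T_*=1$. This proves (1) and (2).

\textbf{Blow-up of the solution.} Let $0<s<1$. By Proposition~\ref{step}(3) and the lower bound on the amplitude in Definition~\ref{layer}, for $t_n\le t\le t_{n+1}$ we have
\[
\|\theta(\cdot,t)\|_{C^s}\ge2^{-j}a_n\lambda_n^s\ge2^{-j}\lambda_n^{\,s-\mu\beta\delta_{q(n)}} .
\]
Since $\delta_{q(n)}\to0$, the right side tends to infinity. This proves (3). Finally, the maximum principle \cite{CC} gives $\|\theta(t)\|_{L^p}\le\int_0^t\|F\|_{L^p}\,dt'$ for $p=2$ and $p=\infty$, which is (4).
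\end{proof}

\end{document}
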